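\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\EE{\mathbf E}
\def\C{\mathcal C}\def\N{\mathcal N}\def\LL{\mathcal L}\def\OO{\mathcal O}
\def\F{\mathcal F}\def\X{\mathbf X}\def\B{\mathbf B}
\def\nn{\nabla}\def\pp{\partial}\def\vv{\varepsilon}\def\la{\lambda}
\def\dd{\delta}\def\kk{\kappa}\def\d{\mathrm d}\def\e{\mathrm e}
\allowdisplaybreaks

\title{\bf Global Well-Posedness of the 3D Burgers Equation with Localized Space-Time White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the vector Burgers equation on $\R^3$, forced by space-time white noise with a smooth and rapidly decreasing amplitude, does not explode. The data and the amplitude may be arbitrarily large. The solution is a distribution, and its norm has moments of all orders. The proof uses the associated SDE depending on future distributions.
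\end{abstract}

\section{Introduction}

A stochastic representation may control a nonlinear PDE which has no energy estimate. The basic example is the Navier--Stokes equation without pressure and incompressibility, that is, the Burgers system
$$\pp_tu+u\cdot\nn u=\Delta u+g,\qquad u:[0,\infty)\times\R^d\to\R^d.$$
Its solution is characterized by
\begin{equation}\label{S0}
\begin{split}
&\d X_s^{t,x}=-u(t-s,X_s^{t,x})\,\d s+\sqrt2\,\d W_s,\qquad X_0^{t,x}=x,\\
&u(t,x)=\EE\Big[u_0(X_t^{t,x})+\int_0^tg(t-s,X_s^{t,x})\,\d s\Big].
\end{split}
\end{equation}
The drift is determined by the future laws of the solutions started from all points. Wang \cite{W} developed a theory of such SDEs and used it to solve nonlinear PDEs whose coefficients and sources are singular functions; see also \cite{CI}. For bounded $g$, \eqref{S0} gives the maximum principle, and hence global regularity, see \cite{PR}.

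In this paper we ask whether global existence survives when $d=3$ and the source is white noise:
\begin{equation}\label{E}
\pp_tu+u\cdot\nn u=\Delta u+g+\chi\xi,\qquad u(0)=u_0.
\end{equation}
Here $\xi$ is an $\R^3$-valued space-time white noise and $\chi$ is a scalar amplitude. The solution has regularity below $-\frac12$. So $u\cdot\nn u$ has to be renormalized, and the maximum principle has no direct meaning. The theory of regularity structures \cite{H,BHZ,CH,BCCH} solves equations of this kind up to a possible explosion time.

For $d=1$, global solutions follow from the Cole--Hopf transform \cite{BCJ}, and scalar equations of KPZ type are treated in \cite{ZZZ}. For $d\ge2$ the solution of \eqref{E} is not a gradient. Global results for the system were obtained in \cite{BGN,OS,BDZZ}, for noises with which the solution is a function. The 2D Navier--Stokes equation with white noise is globally well-posed, by the Gaussian invariant measure \cite{DD} or by the energy \cite{HR}. In 3D it is locally well-posed \cite{ZZ} and has non-unique global solutions \cite{HZZ}. The a priori bounds of \cite{MW,CG} require a superlinear damping. Equation \eqref{E} has no energy identity, no known invariant measure and no damping.

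We show that \eqref{E} is globally well-posed whenever $\chi$ is smooth and rapidly decreasing in space. The mechanism is dispersive. Without forcing, the velocity along \eqref{S0} is a martingale, so a fast path cannot linger where the noise is strong. The work is to show that this gain exceeds the effect of the noise.

Several tools come from elsewhere. We rescale so that the noise is small, as in \cite{MW,CG}, and regard the solution as a functional of its low frequencies, as in \cite{K,Du}. Equation \eqref{Y} is a nudging equation in the sense of \cite{AOT}. The transform \eqref{P} is of Zvonkin type \cite{Z}, built from a family of frozen equations as in \cite{OW}. The field $b$ in Lemma \ref{L6} is a Morawetz multiplier \cite{M}.

Section 2 states the result. Section 3 explains the idea and collects the estimates on the noise. Section 4 reduces \eqref{E} to a classical Burgers equation, and Section 5 completes the proof.

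\section{Main result}

Write $z=(t,x)\in\R^4$ and $\varphi_z^r(t',x')=r^{-5}\varphi\big(\frac{t'-t}{r^2},\frac{x'-x}r\big)$. For $O\subset\R^4$ and $\alpha\in(-3,0)$, the parabolic H\"older space $\C^\alpha(O)$ has the norm
$$\|w\|_{\C^\alpha(O)}=\sup r^{-\alpha}|\langle w,\varphi_z^r\rangle|.$$
The supremum is over $r\in(0,1]$, $z\in\R^4$ and smooth $\varphi$ supported in the unit ball, with $\|\varphi\|_{C^3}\le1$ and $\operatorname{supp}\varphi_z^r\subset O$. The symbol $\nn$ is the spatial gradient, while $\pp^j$ and $C^k$ refer to all four variables. We make the following assumption.

\begin{enumerate}
\item[$(H)$] $u_0$ and $g$ are smooth and bounded, with bounded derivatives of all orders. The function $\chi\in C^\infty(\R^4)$ vanishes for $t\le0$, and for all $T,n,j$,
$$\sup_{t\le T,\,x\in\R^3}(1+|x|)^n|\pp^j\chi(t,x)|<\infty.$$
\end{enumerate}

Fix $\rho\in C_c^\infty(\R^4)$, radial in $x$, with integral one, and let $\xi^\dd=\rho_0^\dd*\xi$. For $\kk\in\R^3$ put
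$$\mathsf C_\kk(\chi,u)=\kk_1\nn\chi^2+\kk_2\nn\chi^4+\kk_3\chi^4u.$$
Let $\kk(\dd)$ be the BPHZ renormalization constants, specified in the proof of Lemma \ref{L1}. They do not depend on $(u_0,g,\chi)$. By the maximum principle,
\begin{equation}\label{ED}
\pp_tu^\dd+u^\dd\cdot\nn u^\dd=\Delta u^\dd+g+\chi\xi^\dd+\mathsf C_{\kk(\dd)}(\chi,u^\dd),\qquad u^\dd(0)=u_0,
\end{equation}
has a unique smooth solution which is bounded, with all its derivatives, on bounded time intervals. As usual, the solution of \eqref{E} is the limit of $u^\dd$ as $\dd\to0$. The theorem says that this limit exists for all time.

\begin{thm}\label{T1}
Assume $(H)$. There is a random distribution $u$ on $(0,\infty)\times\R^3$ such that the following hold for any $T>0$ and $\alpha\in(-1,-\frac12)$.
\begin{enumerate}
\item[$(1)$] $u^\dd\to u$ in probability in $\C^\alpha((0,T)\times\R^3)$ as $\dd\to0$.
\item[$(2)$] $\E\|u\|_{\C^\alpha((0,T)\times\R^3)}^n<\infty$ for every $n\ge1$.
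\item[$(3)$] In this norm, $u$ is continuous in probability with respect to $(u_0,g)\in C_b^\infty$.
\end{enumerate}
\end{thm}

\paragraph{Remark 2.1.}
(a) The proof allows any fixed vector to be added to $\kk(\dd)$. In particular, no sign of $\kk_3$ is used.

(b) If $\chi$ vanishes near $t=0$, then by deterministic smoothing $u_0$ need only be bounded and measurable.

(c) The amplitude may equal an arbitrarily large constant on an arbitrarily large ball. However, its decay at infinity is essential to the proof. We do not settle the case of spatially homogeneous noise, on $\R^3$ or on the torus.

\section{Some lemmas}

We first explain the idea. Zoom in at a small scale $\la$, so that a velocity of size $\la^{-1}$ becomes of size one. The noise then has amplitude $\vv=\sqrt\la$ and lives on a region of diameter $\la^{-1}$. Dispersion gives a gain of order $\la=\vv^2$ per unit time, whereas the noise has size $\vv$. Even after its linear effect is removed, errors of size $\vv^2+\vv|\nn u|$ remain, and these are exactly critical. We improve them by a small power of $\la$ where the velocity is nearly constant. The time spent by \eqref{S0} elsewhere is controlled by the quadratic variation of the velocity.

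\paragraph{Reductions.} Fix $T$. Extend the solution of \eqref{E} with $\chi=0$ smoothly to $t<0$ so that it vanishes for $t\le-1$, and define $g$ for $t<0$ by the equation. Since $\chi$ is flat at $t=0$, we may then assume that \eqref{ED} holds on $\R^4$, with $u^\dd=g=0$ for $t\le-1$. We may also assume $g=\chi=0$ for $t\ge T+1$.

Let $\la\in2^{-\mathbb N}$ be small and $0<\dd\le\la$. With a large absolute constant $A\ge24$, to be fixed in Lemma \ref{L5}, set
$$\vv=\la^{1/2},\qquad \tau=\la^{-1/100},\qquad \ell=\tau^{1/A},\qquad R=\ell^3.$$
From now on $u,g,\chi,\xi$ denote the functions
$$\la u^\dd,\quad \la^3g,\quad \vv\chi,\quad \la^{5/2}\xi^\dd\qquad\text{evaluated at }(\la^2t,\la x).$$
So $\xi$ is a white noise mollified at scale $\dd/\la$, and \eqref{ED} holds with the constants $\kk=(\la\kk_1(\dd),\kk_2(\dd),\kk_3(\dd))$.

Constants $C$ do not depend on $\la,\dd$ or the realization of the noise. We write $U\preceq V$, or $U=\OO(V)$, if $|U|\le C\ell^mV$ with an absolute exponent $m$, which in particular does not depend on $A$. For $c\in\R^3$ let
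\begin{gather*}
H_c=\pp_t+c\cdot\nn-\Delta,\qquad B(w,w')=w\cdot\nn w'+w'\cdot\nn w,\\
Q_r(z)=[t-r,t]\times\{x':|x'-x|\le r\},\qquad \F_j=\{z:|\la x|\ge j\ell^{1/20}\}.
\end{gather*}

Let $K$ be the truncated heat kernel of \cite[Lemma 7.7]{H}. It is radial in $x$ and supported in $\{t\ge0,\ |z|\le1\}$, and $\phi:=\dd_0-H_0K$ is smooth. Since $u=\phi*u+K*H_0u$, the function $w=u$ solves
\begin{equation}\label{FP}
w=\psi+K*(\chi\xi-N),\qquad N=w\cdot\nn w-\mathsf C_\kk(\chi,w),
\end{equation}
with the smooth input $\psi=\phi*u+K*g$. The next lemma, in which $\psi$ and $\chi$ are arbitrary, is all we need from regularity structures. Let $\omega(z)=(1+\la^8|z|^2)^{1/2}$.

\begin{lem}\label{L1}
There are an absolute constant $\eta_*\in(0,\frac14)$ and a random variable $\N\ge1$, with $\E\N^n\le C_n\la^{-17}$ for all $n$, such that the following hold on any half space $\{t\le t_0\}$. For $(\psi,\chi)$ in the ball
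\begin{equation}\label{BALL}
\|\psi\|_{C^5}+\N\|\omega\chi\|_{C^5}<\eta_*,
\end{equation}
\eqref{FP} has a solution $w=w[\psi,\chi]$, $N=N[\psi,\chi]$, with $w$ and $\nn w$ bounded.
\begin{enumerate}
\item[$(1)$] The map $(\psi,\chi)\mapsto(w,N,\chi\xi)\in\C^{-3/4}\times\C^{-9/4}\times\C^{-11/4}$ is smooth and vanishes at $0$. In the norm \eqref{BALL}, each of its derivatives is bounded by an absolute constant. Moreover, $|w[\psi,0]|+|\nn w[\psi,0]|\le C\|\psi\|_{C^5}$.
\item[$(2)$] The solution up to time $t$ depends only on the input up to time $t$. If two inputs agree on $Q_r(z)$, the corresponding $(w,N)$ differ by at most $C\e^{-r}$ on $Q_1(z)$, in the above norms.
\item[$(3)$] For fixed $\la$, the maps $N$ associated with $\dd$ and $\dd'$ differ, uniformly on their common domain, by a quantity tending to zero in probability as $\dd,\dd'\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
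(a) Take the regularity structure of \cite{BHZ} for this subcritical equation, with noise symbol $\Xi$ of degree $-\frac52-\frac1{100}$. We use three results.
\begin{itemize}
\item The BPHZ models of the mollified noises converge in probability. Their norms on a unit box have all moments bounded, uniformly in the box and in the mollification scale \cite{CH}. The main hypothesis, that all trees other than $\Xi$ have degree above $-\frac52$, holds here.
\item On modelled distributions in the sector of the solution, $(U,V)\mapsto U\cdot DV$ is bounded from $\mathcal D^{7/4}\times\mathcal D^{7/4}$ to $\mathcal D^{1/5}$. The integration operator $\mathcal K$ maps $\mathcal D^{1/5}$ to $\mathcal D^{7/4}$ and lifts $K*$. Reconstruction maps a sector of lowest degree $\alpha<0$ to $\C^\alpha$. These estimates have finite range and are locally Lipschitz in the model \cite[Theorems 3.10, 4.7, 5.12]{H}.
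\item Let $\psi,\chi$ be lifted to Taylor polynomials, and let
\begin{equation}\label{AB}
U=\psi+\mathcal K(\chi\Xi-U\cdot DU).
\end{equation}
If $w$ is the reconstruction of $U$, then that of $U\cdot DU$ is $w\cdot\nn w$ minus a counterterm. The counterterm is a sum, over trees of negative degree, of deterministic constants times monomials in $w,\chi$ and their derivatives \cite{BCCH}.
\end{itemize}
Let $\mathfrak m(z)$ be one plus the norm of the model on the unit box at $z$, and put $\N=\log(2/\la)+\sup_z\mathfrak m(z)/\omega(z)$. Summing over boxes gives the moment bound.

Near $z$, use $\Xi/(\N\omega(z))$ in place of $\Xi$ to normalize the basis of trees. The model then has bounded norm. Since $\omega$ is comparable on neighbouring boxes, the above estimates hold with absolute constants for the supremum of the local norms; compare \cite{HL}. So for small $\eta_*$, \eqref{AB} is a quadratic contraction on a small ball of $\mathcal D^{7/4}$, and its solution is analytic in the input. This gives (1) and (3) for the BPHZ counterterm at scale $\dd/\la$. The map also contracts differences in the norm with the extra weight $\e^{-|\cdot-z|}$, and $\mathcal K$ is non-anticipative. This gives (2), inputs on a half space being extended by a local reflection. It remains to compare counterterms.

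(b) A monomial with $n$ factors $\chi$, $j$ factors $w$ and $i$ derivatives, $\pp_t$ counting twice, comes from trees of degree $\frac n2+j+i-3-\frac n{100}$. Its constant vanishes unless $n\ge2$ is even. The law of the noise and the kernel are invariant under permutations and reflections of the coordinates. So the number of vector indices is odd, and the counterterm equals
$$\kk_0\chi^2w+\kk_1\nn\chi^2+\kk_2\nn\chi^4+\kk_3\chi^4w.$$
At mollification scale $\dd$, the last three constants define $\kk(\dd)$. Terms of this form with coefficients at most $C\N$ may be added to \eqref{AB}. By the same count they create no new counterterm, and (a) is unaffected, provided the coefficients converge as $\dd\to0$.

By (a), the Taylor coefficients of $N$ at the origin converge with all moments. Take $\psi=c$ constant, and $\chi=s$ constant on a large box. Near its center, the coefficient of $s^2$ in $N$ is, to first order in $c$,
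$$c\cdot\nn w_2+w_1\cdot\nn w_1-\kk_0c.$$
Here $w_1,w_2$ are stationary and the components of $w_1$ are centered and i.i.d. Hence $\E[w_1\cdot\nn w_1]=\frac16\nn\E|w_1|^2=0$, and the mean of the coefficient is $-\kk_0c$. So $\kk_0$ converges, and we may omit it.

(c) Let $\mathsf s\kk=(\kk_1/2,\kk_2,\kk_3)$. By scaling, $\mathsf s\kk(\dd)$ are the BPHZ constants at mollification scale $2\dd$ for a dilated kernel $K'$, and $K-K'$ is smooth. Equation \eqref{FP} for $K$ is the equation for $K'$ with input $\psi+(K-K')*(\chi\xi-N)$. As $N$ has no linear part, it follows recursively that the Taylor coefficients of $N$, for the kernel $K$ and the constants $\mathsf s\kk(\dd)$, converge. They also converge for the constants $\kk(2\dd)$.

Compare successively the coefficients of $\chi^2$, $\chi^4$ and $\chi^4\psi$, each time absorbing the previous difference as in (b). This shows that $\mathsf s\kk(\dd)-\kk(2\dd)$ converges as $\dd\to0$. By continuity it is bounded for $\dd\le\frac12$. Summing over dyadic scales, $\kk-\kk(\dd/\la)$ converges and is bounded by $C\log(2/\la)\le C\N$. So (b) applies.
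\end{proof}

We return to the rescaled amplitude, for which $\|\omega\chi\|_{C^5}\le C\vv$, and introduce the response to the noise around a constant velocity $c$. Below, always $|c|\le\eta_*/2$. Let
$$\Sigma^c=\sum_{n\ge0}(-c\cdot\nn K)^{*n},\qquad K^c=K*\Sigma^c,\qquad\phi^c=\phi*\Sigma^c,\qquad G^c=(H_c+\ell^{-2})^{-1}.$$
After decreasing $\eta_*$, the series converges in the space of measures with exponential weight. The kernel $\phi^c$ is smooth and decays exponentially. The kernel $K^c$ decays exponentially outside a fixed ball, since $K*(\nn K)^{*4}$ is bounded. All these kernels are supported in $\{t\ge0\}$, and their tails beyond distance $R/10$ are smaller than any power of $\la$. Define
\begin{gather*}
S^c=K^c*(\chi\xi),\qquad D^c=G^c\phi^c*(\chi\xi),\qquad Z^c=\ell^{-2}(H_c+\vv)^{-1}D^c,\\
\mathsf Q^c=S^c\cdot\nn S^c-\kk_1\nn\chi^2,\qquad
J^c=G^c\big[\phi^c*(\mathsf Q^c+B(D^c,S^c))+D^c\cdot\nn D^c\big],\\
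\mathcal T^cw=G^c\big[\phi^c*B(w,S^c)+B(w,D^c)\big].
\end{gather*}
For a matrix $M$, let $I^c(z)M=(\mathcal T^cw)(z)$ with $w(t',x')=M(x'-x-c(t'-t))$.

\begin{lem}\label{L2}
Fix $k\in\mathbb N$. There is an event $\Omega_{\la,\dd}$, of probability at least $1-C_n\la^n$ for every $n$, on which $\N\le\ell^{1/10}$ and, for all $z$ and $c$,
\begin{gather}
|D^c|\le\vv\ell^{1/10},\quad|\pp_cD^c|\le\vv\ell,\quad|Z^c|+|\pp_c\nn Z^c|\le\vv\ell^{-2/5},\quad|\pp_cZ^c|+|\pp_c^2Z^c|\le\ell^{-1},\label{G1}\\
|I^c|\le\vv\ell^{8/5},\qquad|J^c|\le\vv^2\ell.\label{G2}
\end{gather}
The bounds \eqref{G1} also hold for space-time derivatives up to order $k+10$. On $\F_1$ they hold with right sides $\la^3$.
\end{lem}

\begin{proof}
(a) At frequency $\zeta=(\zeta_0,\zeta')$ the symbol of $H_c$ is $\Lambda=\mathrm i(\zeta_0+c\cdot\zeta')+|\zeta'|^2$. Put $r=|\Lambda|^{1/2}$. Then $|\zeta'|\le r$, the image of Lebesgue measure is $Cr^4\d r$, $|\widehat{K^c}|\le C(1+r^2)^{-1}$, and $\widehat{\phi^c}$ decreases rapidly.

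A field $\Gamma*(\chi\xi)$ has standard deviation at most $C\vv\|\widehat\Gamma\|_{L^2}$. Up to rapidly decreasing factors, the symbols are bounded as follows.
$$\begin{array}{l|l|l}
\text{field}&\text{bound on }|\widehat\Gamma|&\|\widehat\Gamma\|_{L^2}\\\hline
D^c&(r^2+\ell^{-2})^{-1}&C\\
\pp_cD^c&(r^2+\ell^{-2})^{-3/2}&C\ell^{1/2}\\
Z^c,\ \pp_c\nn Z^c&r^{-2}(1+\ell^2r^2)^{-1}&C\ell^{-1/2}\\
\pp_cZ^c,\ \pp_c^2Z^c&(r^2+\vv)^{-2}&C\vv^{-3/4}\\
I^c&(r^2+\ell^{-2})^{-2}&C\ell^{3/2}
\end{array}$$
For the last line, multiplication of a kernel by $x-ct$ acts on its symbol as $\mathrm i(\nn_{\zeta'}-c\,\pp_{\zeta_0})$, which sends $\Lambda$ to $2\mathrm i\zeta'$. Space-time derivatives obey the same bounds.

(b) The field $J^c-\E J^c$ lies in the second Wiener chaos. The symbols of $S^c$ and $D^c$ are at most $Cr^{-2}$, and by homogeneity
$$\int r(\tilde\zeta)^{-2}\,r(\zeta-\tilde\zeta)^{-4}\,\d\tilde\zeta\le C\,r(\zeta)^{-1}.$$
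Therefore
$$\operatorname{Var}J^c\le C\vv^4\int_0^\infty(r^2+\ell^{-2})^{-2}(1+r)^{-2}r^3\,\d r\le C\vv^4\log\ell.$$

We next show that $\E J^c\preceq\vv^2\la$. For $Y=\Gamma*(\chi\xi)$ and $Y'=\Gamma'*(\chi\xi)$, independence of the components gives
\begin{equation}\label{MEAN}
\E B(Y,Y')=\nn\,\E[Y_1Y_1'].
\end{equation}
By stationarity of $\xi$, this derivative falls on $\chi$, and $|\nn\chi|\le C\vv\la$. If one kernel is bounded and the other is integrable, \eqref{MEAN} is at most $C\vv^2\la\|\Gamma\|_\infty\|\Gamma'\|_{L^1}$. This handles the terms containing $D^c$.

The term $\mathsf Q^c$ is the part quadratic in $\chi$ of $N-c\cdot\nn w$ at the input $(c,0)$. By Lemma \ref{L1}(1), it is a quadratic form in $\omega\chi\in C^5$, with values in $\C^{-9/4}$ and norm at most $C\N^2$. Modify $\chi$ by a cutoff so that it equals $\chi(z)$ within distance $R$ of $z$. This changes $\E\mathsf Q^c$ by $\OO(\vv^2\la)$. For the modified amplitude, \eqref{MEAN} near $z$ involves only the tail of $K^c$, and is negligible. The claim follows.

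(c) The symbol bounds remain valid when $\zeta'$ has an imaginary part of size $\vv/C$. So, at the point $z$, the amplitude in the above standard deviations may be replaced by
$$\sup_{z'}\e^{-\vv|x-x'|/C}|\chi(z')|\le C_n\vv(1+|\la x|)^{-n}.$$
One more derivative in $(z,c)$ costs at most a power of $\la^{-1}$. Apply hypercontractivity on a grid in $(z,c)$ whose mesh is a large power of $\la$, and Sobolev's inequality between grid points. Outside an event of probability $C_n\la^n$, every centered field is then bounded by $\ell^{1/20}$ times the bound on its standard deviation in (a) or (b), and by $\la^4$ on $\F_1$. The estimate on $\N$ follows from its moments.
\end{proof}

\section{Reduction to a classical equation}

In this section, and in Lemmas \ref{L5} and \ref{L6}, we fix a realization in $\Omega_{\la,\dd}$, with $\la$ small. Let $\psi=\phi*u+K*g$. For an absolute constant $\eta_0$, small compared with $\eta_*$, set
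$$t_*=\sup\big\{t_0\le T\la^{-2}:\ \|\psi\|_{C^5(\{t\le t_0\})}\le\eta_0\big\}.$$
All functions are considered on $\{t\le t_*\}$. Our aim is to prove $t_*=T\la^{-2}$.

Both $u$ and $w[\psi,\chi]$ solve the Volterra equation \eqref{FP} and vanish for $t\le-\la^{-2}$. By Gronwall's inequality they coincide. Thus $\|u\|_{\C^{-3/4}}\le C$, and $|\pp^j\psi|\le C_j$ for all $j$.

Let $v=w[\psi,0]$, that is, $v=\psi-K*(v\cdot\nn v)$. Then $|v|+|\nn v|\le C\eta_0\le\eta_*/4$. Differentiating the equation repeatedly gives $|\pp^jv|\le C_j$. With $N=N[\psi,\chi]$, we have
\begin{equation}\label{V}
\begin{split}
&u-v=K*(\chi\xi-N+v\cdot\nn v),\\
&H_0v+v\cdot\nn v=f:=g+\phi*(\chi\xi-N+v\cdot\nn v).
\end{split}
\end{equation}
By Lemma \ref{L1}(1), $|\pp^jf|\le C_j\vv\ell$. By Lemma \ref{L1}(1)--(2) and the decay of $\chi$, $|f|\le C\la^3$ on $\F_1$.

The force $f$ is still too large, so we smooth $v$ once more. Let $y$ vanish for $t\le-\la^{-2}$ and solve
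\begin{equation}\label{Y}
\LL y=\mu(v-y),\qquad\LL:=\pp_t+y\cdot\nn-\Delta,\qquad\mu:=\ell^{-2}+\ell^2|\nn v|^2.
\end{equation}
By the maximum principle, $y$ exists up to $t_*$ and $|y|\le\eta_*/4$. The difference $D=v-y$ satisfies
\begin{equation}\label{D}
\LL D+D\cdot\nn v+\mu D=f.
\end{equation}
Since $\mu\ge2|\nn v|$, we have $(\LL+\frac12\ell^{-2})|D|\le|f|$. The Feynman--Kac formula and interior parabolic estimates at scale $\ell^{-1}$ give
\begin{equation}\label{DB}
|\pp^jD|\le C_j\vv\ell^{2|j|+3},\qquad D\preceq\la^3\ \text{ on }\F_2.
\end{equation}

We call a function $w$ \emph{tame} if $|\pp^jw|\le C\ell^{2|j|+m}$ for all $|j|\le k$, with an absolute $m$. If $k$ is large enough in terms of $A$, a function which is tame on $Q_{r+1}(z)$ satisfies
\begin{equation}\label{TAME}
\|w\|_{C^7(Q_r(z))}\preceq\int_{Q_{r+1}(z)}|w|+\vv^{10}.
\end{equation}
To see this, mollify $w$ at scale $\ell^{-3}$ with a kernel supported in $\{t\ge0\}$ whose moments of orders $1,\dots,k$ vanish. The mollified function is bounded in $C^7$ by $C\ell^{33}\int|w|$, and the error by $C\ell^{m+21-k}$. We use this $k$ in Lemma \ref{L2}. Then $\psi,v,y,D^c,Z^c$ are tame, as are their first few derivatives and products of these.

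Define
$$F(z)=\mu D(z)-\ell^{-2}D^c(z)\big|_{c=y(z)},\qquad h^c=y-Z^c,\qquad a(z,c)=\vv+\sup_{Q_{10R}(z)}|y-c|.$$
Thus $F$ is what remains of the force in \eqref{Y} after its part linear in the noise is removed. Clearly $F\preceq\vv$.

\begin{lem}\label{L4}
For any $z$ and $c$, with $a=a(z,c)$,
\begin{gather}
\|H_ch^c\|_{C^2(Q_{2R}(z))}\preceq a^2,\label{A1}\\
|F(z)|\le C\ell^{-1/4}\vv\big(\vv+|\nn y(z)|\big)+\OO\Big(\vv a^2+\vv\sup_{Q_{2R}(z)}|\nn^2h^c|\Big).\label{A2}
\end{gather}
\end{lem}

\begin{proof}
Both bounds are trivial if $a\ge\ell^{-m}$ for an absolute $m$, so we assume the contrary, with $m$ large. Write $Q_r=Q_r(z)$. Each time a kernel is applied we shrink the cylinder by $R$; the tails are smaller than $\vv^{10}$ and are not displayed.

(a) \emph{Expansion of $f$.} Let $q=N-v\cdot\nn v-c\cdot\nn(u-v)$. Solving \eqref{V} for $u-v$, we get
\begin{equation}\label{F}
u-v=K^c*(\chi\xi-q),\qquad f=g+\phi^c*(\chi\xi-q).
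\end{equation}
We have $q=\Psi(\psi,\chi)-\Psi(\psi,0)$, where
$$\Psi=N-c\cdot\nn w=(w-c)\cdot\nn w-\mathsf C_\kk(\chi,w)$$
is regarded as a function of the input. Its Taylor polynomial of degree two at $(c,0)$ is
$$(w_1+S^c)\cdot\nn(w_1+S^c)-\kk_1\nn\chi^2,\qquad w_1=\Sigma^c*(\psi-c).$$
By \eqref{DB} and \eqref{TAME}, $v-c$ and $\psi-c=v-c+K*(v\cdot\nn v)$ are $\OO(a)$ in $C^6(Q_{9R})$. By Lemma \ref{L1}(2), we may cut off $\psi-c$ outside $Q_{8R}$, so that it is $\OO(a)$ on the whole half space up to time $t$. Moreover,
$$w_1=v-c+K^c*((v-c)\cdot\nn v)=v-c+\OO(a^2)\quad\text{in }C^5(Q_{7R}).$$
Write $q=\int_0^1\pp_s\Psi(\psi,s\chi)\,\d s$ and expand the integrand to first order. Lemma \ref{L1}(1) yields
\begin{equation}\label{Q}
q=B(v-c,S^c)+\mathsf Q^c+\OO(\vv a^2)\quad\text{in }\C^{-9/4}(Q_{7R}).
\end{equation}
In particular $q=\OO(\vv a)$ in this norm.

(b) \emph{Expansion of $D$.} By \eqref{D}, \eqref{F} and $|g|\le C\vv^6$, on $Q_{6R}$ we have
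\begin{equation}\label{DD}
(H_c+\ell^{-2})(D-D^c)=-\phi^c*q-B(y-c,D)-D\cdot\nn D+\OO(\vv a^2).
\end{equation}
The right side is $\OO(\vv a)$, so $D-D^c=\OO(\vv a)$ on $Q_{5R}$, and then also in $C^7(Q_{4R})$ by \eqref{TAME}. Since
$$H_ch^c=\ell^{-2}(D-D^c)+\ell^2|\nn v|^2D-(y-c)\cdot\nn y+\vv Z^c,$$
this proves \eqref{A1}. Now insert \eqref{Q}, $v=y+D$ and $D=D^c+\OO(\vv a)$ into \eqref{DD}. We obtain
\begin{equation}\label{D2}
(D-D^c)(z)=-J^c(z)-\mathcal T^c(y-c)(z)+\OO(\vv a^2).
\end{equation}

(c) \emph{Proof of \eqref{A2}.} We have $a(z,y(z))\le2a(z,c)$, and $|\nn^2h^{y(z)}-\nn^2h^c|\le C\vv a(z,c)$ by \eqref{G1}. So it suffices to take $c=y(z)$. Decompose
$$y(z')-c=\big[Z^c(z')-Z^c(z)\big]+\nn h^c(z)\big(x'-x-c(t'-t)\big)+\tilde h(z').$$
By \eqref{A1}, $(\pp_t+c\cdot\nn)h^c=\Delta h^c+\OO(a^2)$. Taylor's formula and \eqref{TAME} then give
$$\|\tilde h\|_{C^5(Q_R)}\preceq\sup_{Q_{2R}}|\nn^2h^c|+a^2.$$
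Since $\|S^c\|_{\C^{-3/4}}+\|D^c\|_{C^1}\le C\vv\ell^{1/10}$, each of the three pieces $w$ satisfies
$$\ell^{-2}|\mathcal T^cw(z)|\le C\vv\ell^{1/10}\|w\|_{C^5(Q_R)}+\vv^{10}.$$
We use this for $\tilde h$, and for the first piece, which contributes at most $C\vv^2\ell^{-3/10}$. For the second piece we use \eqref{G2} instead, and get $\vv\ell^{-2/5}(|\nn y(z)|+C\vv)$. Finally $\ell^{-2}|J^c|\le\vv^2\ell^{-1}$. As $F(z)=\ell^{-2}(D-D^c)(z)+\OO(\vv a^2)$, \eqref{A2} follows from \eqref{D2}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We now use the SDE \eqref{S0} associated with \eqref{Y}. For $z=(t,x)$, let
$$\d X_s=-y(t-s,X_s)\,\d s+\sqrt2\,\d W_s,\qquad X_0=x,\qquad\X_s=(t-s,X_s).$$
The noise $\xi$ remains fixed, and $\EE$ is the expectation over the auxiliary Brownian motion $W$. By It\^o's formula,
\begin{equation}\label{ITO}
w(z)=\EE w(\X_s)+\EE\int_0^s\LL w(\X_r)\,\d r.
\end{equation}

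\begin{lem}\label{L5}
If $A$ is large enough, then for all $z$ and $s\ge0$,
$$\EE\int_0^s|F|(\X_r)\,\d r\le C\ell^{-1/4}\Big(\vv^2s+\EE\int_0^s|\nn y|^2(\X_r)\,\d r\Big)+\vv\tau^2.$$
\end{lem}

\begin{proof}
Let $c=y(z)$ and
$$\B_s=(t-s,\ x-cs+\sqrt2W_s),\qquad\mathcal E=\vv^2+\EE\int_0^{3\tau}|\nn y|^2(\X_r)\,\d r.$$

(a) \emph{Comparison of $\X$ and $\B$.} Since $\LL y\preceq\vv$, It\^o's formula and Doob's inequality give, for large $A$,
\begin{equation}\label{DOOB}
\EE\sup_{s\le3\tau}|y(\X_s)-c|^2\le\tau^3\mathcal E.
\end{equation}
So $|y(\X_s)-c|$ reaches $\tau^{-1}$ before time $3\tau$ with probability at most $\tau^5\mathcal E$. Replace the drift by $-c$ after this hitting time. On $[0,3\tau]$, the law of the modified process has a Girsanov density with respect to that of $\B$, and the exponent has quadratic variation at most $2/\tau$. Under either law, the density lies in $[\frac12,2]$ outside an event of probability $C\e^{-\tau/C}$. Hence, for bounded $w\ge0$ and $s\le3\tau$,
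\begin{equation}\label{CMP}
\EE w(\X_s)\le2\EE w(\B_s)+\tau^6\mathcal E\|w\|_\infty,\qquad
\EE w(\B_s)\le2\EE w(\X_s)+\tau^6\mathcal E\|w\|_\infty.
\end{equation}

(b) \emph{Suprema over cylinders.} Let $s\in[\tau,\frac52\tau]$ and $z'=(-r,x')\in Q_{11R}(0)$. The laws of $\B_s+z'$ and $\B_{s+r}$ are Gaussian on the same time slice, and their means and variances differ by at most $CR$. As $\tau\ge R^8$, the ratio of their densities is at most $2$ outside a set of probability $C\e^{-\tau^{1/4}}$. Together with \eqref{TAME}, this gives, for tame $w$ and $i=1,2$,
\begin{equation}\label{SUP}
\EE\sup_{Q_{10R}(\B_s)}|w|^i\preceq\int_s^{s+11R}\EE|w|^i(\B_r)\,\d r+\vv^2.
\end{equation}
Taking $w=y-c$, and using \eqref{CMP} and \eqref{DOOB}, we get
\begin{equation}\label{EA}
\EE\,a(\B_s,c)^2\preceq\tau^6\mathcal E,\qquad s\in[\tau,\tfrac52\tau].
\end{equation}

(c) \emph{The Hessian of $h^c$.} Apply Duhamel's formula for $H_c$ over a time $\tau$ to $\nn^2h^c$. In the free term, move one derivative onto the heat kernel. Its logarithmic gradient is at most $\tau^{-1/4}$, except on a set which contributes less than $\vv^2$. For the source term use \eqref{A1} and \eqref{EA}. For $s\in[\tau,\tau+11R]$ this yields
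\begin{align*}
\EE|\nn^2h^c|(\B_s)&\preceq\tau^{-1/4}\EE|\nn h^c|(\B_{s+\tau})+\tau^7\mathcal E\\
&\preceq\tau^{-1/4}\big(\vv+\EE|\nn y|(\X_{s+\tau})\big)+\tau^7\mathcal E,
\end{align*}
where the second line uses \eqref{G1} and \eqref{CMP}.

(d) \emph{Conclusion.} Apply \eqref{A2} at the point $\X_\tau$, with the present $c$. Estimate its $\OO$ term by \eqref{CMP}, \eqref{SUP}, \eqref{EA} and (c):
\begin{align*}
\EE|F|(\X_\tau)\le{}&C\ell^{-1/4}\vv\big(\vv+\EE|\nn y|(\X_\tau)\big)\\
&+\OO\Big(\vv\tau^{-1/4}\int_{2\tau}^{2\tau+11R}\big(\vv+\EE|\nn y|(\X_r)\big)\d r+\vv\tau^7\mathcal E\Big).
\end{align*}
The exponent $m$ hidden in $\OO$ does not depend on $A$. Fix $A$ so that $\ell^mR\,\tau^{-1/4}\le\ell^{-1}$. Since $\vv\tau^9\le1$, we obtain
$$\EE|F|(\X_\tau)\le C\ell^{-1/4}\Big(\vv^2+\int\EE|\nn y|^2(\X_r)\,\nu(\d r)\Big),$$
where $\nu$ is a probability measure on $[0,3\tau]$ independent of $z$. By the Markov property, we may apply this with $\X_r$ in place of $z$ and integrate over $r\in[0,s-3\tau]$. The remaining times have total length at most $3\tau$, and contribute $\OO(\vv\tau)\le\vv\tau^2$.
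\end{proof}

\begin{lem}\label{L6}
For small enough $\la$ and all $\dd\le\la$, we have $t_*=T\la^{-2}$ on $\Omega_{\la,\dd}$.
\end{lem}

\begin{proof}
(a) \emph{Removing the linear force.} By \eqref{G1} and the contraction principle,
\begin{equation}\label{P}
y(z)=p(z)+Z^{p(z)}(z)
\end{equation}
defines a smooth function $p$ with $|p|\le\eta_*/2$ and bounded first derivatives. It vanishes for $t\le-\la^{-2}$, and $|\nn y|\le2|\nn p|+C\vv$. Since $H_cZ^c=\ell^{-2}D^c-\vv Z^c$, the chain rule gives
\begin{align*}
(1+\pp_cZ)\LL p={}&F+\ell^{-2}(D^y-D^p)+\vv Z-Z\cdot\nn Z\\
&+\sum_{i=1}^3\big\{2(\pp_c\pp_iZ)\,\pp_ip+\pp_c^2Z(\pp_ip,\pp_ip)\big\},
\end{align*}
where $Z^c$ and its derivatives are evaluated at $c=p(z)$. By Lemma \ref{L2} and \eqref{DB},
\begin{equation}\label{LP}
|\LL p|\le2|F|+C\ell^{-1/4}(\vv^2+|\nn p|^2),\qquad\LL p\preceq\la^3\ \text{ on }\F_2.
\end{equation}

(b) \emph{The dispersive gain.} Let $0<2\eta_2\le\eta_1\le\eta_0$ be constants, to be chosen, and set
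$$b(x)=\frac{\eta_2\la x}{\sqrt{1+|\la x|^2}},\qquad\theta(x)=\frac{\eta_2\la}{(1+|\la x|^2)^{3/2}},\qquad\Theta=|p-b|^2.$$
The matrix $\nn b$ is symmetric, $\theta\le\nn b\le\la$, and $(\nn b)b=\theta b$. Hence
$$2\langle(\nn b)p,\,p-b\rangle\ge\langle(\nn b)(p-b),\,p-b\rangle-\langle(\nn b)b,b\rangle\ge\theta(\Theta-\eta_2^2).$$
We have
$$\LL\Theta=2\langle p-b,\ \LL p-(\nn b)(p+Z)+\Delta b\rangle-2|\nn p-\nn b|^2$$
and $|p-b|\le1$. So, with an absolute constant $C_0$,
\begin{equation}\label{TH}
\LL\Theta\le U-\theta(\Theta-\eta_2^2)+C_0\eta_2\la^2,\qquad U:=2|\LL p|-|\nn p|^2+2\la|Z|.
\end{equation}

Let $s_1=\la^{-3/4}$. We claim that, as $\la\to0$, uniformly in $z$ and $s\le s_1$,
\begin{equation}\label{U}
\EE\int_0^sU(\X_r)\,\d r\le o(1)\,s_1\big(\theta(x)+\la^2\big).
\end{equation}
By \eqref{LP} and Lemma \ref{L5}, all gradient terms are absorbed by $-|\nn p|^2$. So the left side is at most
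$$C\ell^{-1/4}\la s_1+4\vv\tau^2\le C\ell^{-1/4}\la s_1.$$
If $z\notin\F_3$, then $\theta(x)\ge C^{-1}\eta_2\la\ell^{-3/20}$, and \eqref{U} follows. If $z\in\F_3$, the path stays in $\F_2$ up to time $s_1$, except with probability less than $\la^3$. There $U\le\OO(\la^3)$, and \eqref{U} follows again.

(c) \emph{The maximum principle.} Take $\eta_2$ so small that $C_0\eta_2\le\frac{\eta_1^2}{4(T+2)}$, and let
$$m(t)=\frac{\eta_1^2}2\Big(1+\frac{\la^2t+2}{T+2}\Big),\qquad t\in[-2\la^{-2},T\la^{-2}].$$
We claim that $\sup_x\Theta(t,x)<m(t)$ up to time $t_*$. This holds for $t\le-\la^{-2}$, where $\Theta=|b|^2$. Suppose that equality first occurs at $t_1\le t_*$, and choose $z=(t_1,x)$ with $\Theta(z)\ge m(t_1)-\la^3$.

By \eqref{ITO}, \eqref{TH} and \eqref{U}, for $s\le s_1$,
$$\EE\Theta(\X_s)\ge\Theta(z)-C\la s_1\ge\tfrac12\eta_1^2-o(1).$$
Since $|\nn\log\theta|\le3\la$ and $|X_s-x|\le s_1+\sqrt2|W_s|$, we also have $\EE|\theta(X_s)-\theta(x)|=o(\theta(x))$. Consequently
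$$\EE\big[\theta(\Theta-\eta_2^2)\big](\X_s)\ge\tfrac18\eta_1^2\,\theta(x),\qquad s\le s_1.$$
This absorbs the term $o(1)\theta(x)$ in \eqref{U}. Using \eqref{ITO} again, with $s=s_1$, we find
$$m(t_1)-\la^3\le m(t_1-s_1)+s_1\la^2\big(C_0\eta_2+o(1)\big).$$
But $m(t_1)-m(t_1-s_1)=\frac{\eta_1^2}{2(T+2)}s_1\la^2$. For small $\la$ this is a contradiction.

(d) By (c), $|p-b|\le\eta_1$, so $|v|\le3\eta_1$ and $|\psi|\le C\eta_1$ up to time $t_*$. Also $\|\psi\|_{C^{10}}\le C$. For small $\la$ these constants are absolute. By interpolation, $\|\psi\|_{C^5}\le C\eta_1^{1/2}\le\eta_0/2$, once $\eta_1$ is chosen small. The norm in the definition of $t_*$ is continuous in $t_0$. Hence $t_*=T\la^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix a small $\la$ and let $\dd,\dd'\le\la$. We work in the rescaled variables, and a prime marks the objects associated with $\dd'$. By Lemma \ref{L6}, on $\Omega_{\la,\dd}\cap\Omega_{\la,\dd'}$ both inputs stay in the ball \eqref{BALL} up to time $T\la^{-2}$. From $\psi=\phi*u+K*g$ we get the closed equation
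$$H_0\psi=g+\phi*\big(\chi\xi-N[\psi,\chi]\big).$$
Let $e(t_0)=\|\psi-\psi'\|_{C^5(\{t\le t_0\})}$. By Duhamel's formula and Lemma \ref{L1},
\begin{equation}\label{GR}
e(t_0)\le C\int_{-\la^{-2}}^{t_0}\big(e(t)+r_{\dd,\dd'}\big)\,\d t,
\end{equation}
where $r_{\dd,\dd'}\to0$ in probability. Here we used Lemma \ref{L1}(3), and the standard fact that $\chi\xi$ converges in $\C^{\alpha-2}$ with all moments.

By Gronwall's inequality, $\psi-\psi'\to0$ in $C^5$, and then $N-N'\to0$ in $\C^{-9/4}$, in probability on this event. Since $u=\psi+K*(\chi\xi-N)$, the Schauder estimate gives $u-u'\to0$ in $\C^\alpha$ in the same sense. The complement of the event has probability at most $C\la$, and $\la$ is arbitrary. So the original solutions $u^\dd$ are Cauchy in probability, which proves (1).

On $\Omega_{\la,\dd}$, the same formula bounds the rescaled solution in $\C^\alpha$ by $C(1+\|\chi\xi\|_{\C^{\alpha-2}})$. Undoing the scaling and letting $\dd\to0$, the limit satisfies
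$$\P\big(\|u\|_{\C^\alpha((0,T)\times\R^3)}>\la^{-2}\big)\le C_n\la^n$$
for every $n$ and all small dyadic $\la$. This proves (2).

Finally, the extension at the beginning of Section 3 can be chosen continuous in $(u_0,g)$, and all constants are uniform on bounded subsets of $C_b^\infty$. For two sets of data, \eqref{GR} holds with $\|g-g'\|_{C^5}$ added to $r_{\dd,\dd'}$. This proves (3).
\end{proof}

\end{document}
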